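\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb,eucal}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ep}{\varepsilon}

\title[Quotients of powers of long chains]{Symmetric chain decomposition of quotients of powers of long chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an arbitrary group of permutations of $n$ letters. We prove that $(\mathcal P\times C)^n/G$ is a symmetric chain order whenever $\mathcal P$ is a symmetric chain order and $C$ is a sufficiently long chain. In particular, Young's lattice $L(n,m)$ has a symmetric chain decomposition for each fixed $n$ and all sufficiently large $m$.
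\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Let $\cP$ be a finite poset with a rank function $\rk:\cP\to\bZ_{\ge0}$, and write $\rk(\cP)$ for the sum of the largest and smallest ranks. A saturated chain $x_0\lessdot\dots\lessdot x_\ell$ has {\em length} $\ell$, and is {\em symmetric} if $\rk(x_0)+\rk(x_\ell)=\rk(\cP)$. A partition of $\cP$ into such chains is a {\em symmetric chain decomposition}, and a poset which has one is a {\em symmetric chain order}. A subgroup $G\le S_n$ acts on $\cP^n$ by permuting the factors. The orbits form a ranked poset $\cP^n/G$, in which one orbit lies below another if this holds for some pair of representatives.

Products of symmetric chain orders are symmetric chain orders \cite{dB}. After work on binary necklaces by Griggs, Killian and Savage \cite{GKS} and Jordan \cite{J} (see also \cite{HS}), Dhand \cite{D1} proved that $\cP^n/\bZ_n$ is a symmetric chain order whenever $\cP$ is. Groups generated by powers of disjoint cycles, and wreath products of these, are treated in \cite{DMT,DT}. Duffus and Thayer \cite{DT} ask whether $\bZ_n$ can be replaced by any $G\le S_n$. When $\cP$ is a two-element chain, this is a conjecture of Canfield and Mason \cite{CM}. When $\cP$ is a chain of length $m$ and $G=S_n$, the quotient is the lattice $L(n,m)$ of partitions inside an $n\times m$ rectangle, and the question is a conjecture of Stanley \cite{S1}. Stanley's conjecture is known when $\min(n,m)\le4$ \cite{R,L,We}, and Wen has given computer proofs for $\min(n,m)=5$ and $6$ \cite{W5,W6}. Partial decompositions appear in \cite{D2,DST}. In general, even the fractional version is listed as open in \cite{HRTW}.

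We show that every group can be allowed, at the price of multiplying $\cP$ by a long chain.

\begin{thm}\label{Main}
For every $n$ there is a constant $K_n$ with the following property. If $\cP$ is a symmetric chain order, $C$ is a chain of length at least $K_n(1+\rk(\cP))$, and $G$ is any subgroup of $S_n$, then $(\cP\times C)^n/G$ is a symmetric chain order.
\end{thm}

Taking $\cP$ to be a point gives the following.

\begin{cor}
If $C$ is a chain of length $m\ge K_n$, then $C^n/G$ is a symmetric chain order for every $G\le S_n$. Equivalently, the Canfield--Mason conjecture holds for $S_m\wr G\le S_{mn}$. In particular, $L(n,m)$ is a symmetric chain order for all $m\ge K_n$.
\end{cor}

We do not remove the factor $C$, which is unnecessary for $G=\bZ_n$ by Dhand's theorem. Thus the full conjectures remain open. We also give no estimate for $K_n$.

Here is the plan of the proof. As in \cite{D1,DT}, it is enough to treat a quotient $Q$ of a product of $n$ chains, and in our case these chains have nearly equal lengths. Following Griggs \cite{G}, we grow symmetric chains outwards from the middle of $Q$, one level at a time. Griggs assumes the normalized matching property, which $Q$ need not have. In Section 3 we prove shadow estimates which replace it, except in a bounded number of levels at each end of $Q$.

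These last levels are handled in Section 4. We reserve a bundle of chains near the center of $Q$, inside which strands can be permuted. The shadow estimates have enough slack to let us influence which chains stop at each step, and we use this to ensure that all of the longest chains pass through the bundle. In Section 5 we permute these chains so that they join the two ends of $Q$ correctly. Reserving a flexible structure for use at the end is in the spirit of the absorbing method \cite{RRS}.

\section{Generalities on box quotients}

A {\em box} of dimension $k\ge0$ with {\em sides} $m_1,\dots,m_k$ is the poset
\[ B=[0,m_1]\times\dots\times[0,m_k]\subset\bZ^k, \]
ranked by the sum of the coordinates. If $G\le S_k$ only permutes coordinates with equal sides, we call $Q=B/G$ a {\em box quotient}. We often describe its elements by representatives. The elements covering the orbit of $x$ are the orbits of the points $x+e_a\in B$, where $e_1,\dots,e_k$ is the standard basis. So each element has at most $k$ upper covers and at most $k$ lower covers.

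Put $N=\sum m_a$. Let $Q_i$ be the level of rank $i$, and let $q_i=|Q_i|$. The {\em depth} of this level is $N-i$. {\em Complementation}, $(x_a)\mapsto(m_a-x_a)$, is an order-reversing involution of $Q$. For $X\subset Q_i$, let $\nabla X\subset Q_{i+1}$ and $\Delta X\subset Q_{i-1}$ be the sets of upper and lower covers of elements of $X$. These are the {\em shadows} of $X$. The {\em surplus} of $X$ is
\[ s(X)=|\nabla X|-|X|. \]

Besides Hall's theorem and the basic theory of network flows, we use four known results.
\begin{enumerate}
\item[(A)] (Stanley \cite{S2}.) In a box quotient, $q_i\le q_{i+1}$ for $i<N/2$.
\item[(B)] (Clements--Lindstr\"om \cite{CL}.) In a box with $m_1\le\dots\le m_k$, among the subsets of a given level with a given size, the lexicographically last one has the smallest upper shadow.
\item[(C)] (Loomis--Whitney \cite{LW}.) If $d\ge2$ and a finite set $Y\subset\bZ^d$ meets at most $t$ lines in each coordinate direction, then $|Y|^{d-1}\le t^d$.
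\item[(D)] (Ford--Fulkerson \cite{FF}.) Two families $(A_i)_{i=1}^r$ and $(B_j)_{j=1}^r$ of finite sets have a common transversal if
$|\bigcup_{i\in I}A_i\cap\bigcup_{j\in J}B_j|\ge|I|+|J|-r$ for all $I,J$.
\end{enumerate}

Let $R\subset Q$, and put $R_i=R\cap Q_i$. A {\em decomposition of $R$ down to level $j$}, where $j\le N/2$, is a partition of $R_j\cup\dots\cup R_{N-j}$ into symmetric chains of $Q$. The chains which meet $R_j$ are called {\em long}. To {\em extend} the decomposition to level $j-1$ is to prolong some long chains at both ends, using up $R_{j-1}$ and $R_{N-j+1}$. The other long chains are said to {\em stop}. Part (1) of the next lemma is the inductive step of \cite{G}.

\begin{lem}\label{Extend}
Suppose $|R_i|=|R_{N-i}|=r$, and $R$ is decomposed down to level $i+1$. Identify the set $\Lambda$ of long chains with both $R_{i+1}$ and $R_{N-i-1}$. For $X\subset R_i$ and $Y\subset R_{N-i}$, take shadows inside $R$, so that $\nabla X,\Delta Y\subset\Lambda$.

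(1) If $|\nabla X\cap\Delta Y|\ge|X|+|Y|-r$ for all $X,Y$, then the decomposition extends to level $i$.

(2) Suppose $\omega:\Lambda\to[0,1]$ has total weight $|\Lambda|-r$, and
\[ \omega(\nabla X)\le|\nabla X|-|X|,\qquad \omega(\Delta Y)\le|\Delta Y|-|Y| \]
for all $X,Y$. Then for each $W\subset\Lambda$ there is an extension in which at least $\omega(W)$ chains of $W$ stop.
\end{lem}

\begin{proof}
Part (1) follows from (D). For (2), the weighted form of Hall's theorem lets us send one unit from each element of $R_i$ along covering relations, so that each $c\in\Lambda$ receives at most $1-\omega(c)$. These capacities add up to $r$, so they are all attained. The same holds for $R_{N-i}$. Together these give a flow of value $r$ from $R_i$ through $\Lambda$ to $R_{N-i}$, with at most one unit through each vertex. It is a convex combination of integral flows of this kind. Each of those is an extension, and the average number of chains of $W$ which stop is $\omega(W)$.
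\end{proof}

Our main argument needs dimension at least five. The smaller dimensions reduce to known cases.

\begin{prop}\label{Small}
Every box quotient of dimension at most four is a symmetric chain order.
\end{prop}

\begin{proof}
We go through the groups up to conjugacy. If $G$ is a product of full symmetric groups on disjoint sets, then $Q$ is a product of lattices $L(k,m)$ with $k\le4$, and \cite{R,L,We} apply. The groups $\bZ_4$ and $S_2\wr\bZ_2$ are covered by \cite{D1}, the second quotient being $L(2,m)^2/\bZ_2$.

For $A_k$ with $k=3,4$, each orbit is represented either by a weakly decreasing vector, or by a strictly decreasing vector with its first two entries exchanged. This splits $[0,m]^k/A_k$ into copies of $L(k,m)$ and $L(k,m-k+1)$, both centered at the middle rank. (The second is empty if $m<k-1$.) A fixed coordinate only contributes a chain as a factor.

For $\langle(12)(34)\rangle$, each orbit has a unique representative with either $x_1\ge x_2$ and $x_3\ge x_4$, or $x_1>x_2$ and $x_3<x_4$. This gives centered copies of $L(2,m_1)\times L(2,m_3)$ and $L(2,m_1-1)\times L(2,m_3-1)$. The last group is the transitive Klein four-group. Its additional elements exchange the two factors in each of these pieces, so \cite{D1} applies again.
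\end{proof}

\section{Shadows}

By a {\em cubical sequence} we mean a sequence of box quotients with fixed dimension and group, together with a parameter $m\to\infty$, such that all sides are $(1+o(1))m$.

Let $f_k$ be the density of a sum of $k$ independent uniform random variables on $[0,1]$, so that $f_k(u)=\int_{u-1}^uf_{k-1}$. For $k\ge2$ and $0<u<k$, define
\[ \beta_k(u)=f_k'(u)/f_k(u), \]
with $\beta_2(1)=0$. Put $\beta_k(u)=-\infty$ for $u\ge k$. By symmetry, $\beta_k(k-u)=-\beta_k(u)$ on $(0,k)$. For $k\ge3$ we have $\beta_k(u)=(k-1)/u$ on $(0,1]$, and
\begin{equation}\label{Mean}
\beta_k(u)=\int_{u-1}^u\beta_{k-1}f_{k-1}\Big/\int_{u-1}^uf_{k-1}\qquad(0<u<k),
\end{equation}
where the integrals are restricted to $(0,k-1)$. The function $\beta_2$ is strictly decreasing on $(0,2)$. Since \eqref{Mean} is a weighted mean over a sliding window, induction shows that $\beta_k$ is strictly decreasing on $(0,k)$, and that
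\begin{equation}\label{Mono}
\beta_{k-1}(u)<\beta_k(u)\qquad(k\ge3,\ 0<u<k).
\end{equation}

We begin with sets which fill a positive proportion of a level.

\begin{lem}\label{Dense}
In a cubical sequence of dimension $k\ge3$, let $Q_i$ have depth $(u+o(1))m$. Then
\[ |G|\,q_i=(f_k(u)+o(1))m^{k-1},\qquad |G|(q_{i+1}-q_i)=(-f_k'(u)+o(1))m^{k-2}. \]
If $0<u<k$, $X\subset Q_i$ and $|X|/q_i\to\mu>0$, then
\[ \liminf\frac{m\,s(X)}{|X|}\ge-\beta_k(u), \]
and the inequality is strict if $\mu<1$.
\end{lem}

\begin{proof}
First let $G$ be trivial, and arrange the sides in increasing order. Let $g(j)$ count the points of depth $j$ in the box with sides $m_2,\dots,m_k$. Uniformly in $j$,
\[ g(j)=(f_{k-1}(j/m)+o(1))m^{k-2}. \]
This is a direct count for two sides, and follows by Riemann sums for more. Put $d=N-i$ and $U_h=\{x\in B\mid m_1-x_1<h\}$, where $0\le h\le m_1+1$. The set $U_h$ has $\sum_{0\le j<h}g(d-j)$ points of depth $d$. Its number of points of depth $d-1$ exceeds this by $g(d-h)-g(d)$. Taking $h=m_1+1$ gives the first two formulas.

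By (B), we may assume that $X$ consists of all points of $U_h$ of depth $d$, together with some points having $m_1-x_1=h$. Then $\nabla X$ contains every point of $U_h$ of depth $d-1$, except possibly one with $x_2=\dots=x_k=0$. It also contains $x+e_2$ for all but $O(m^{k-3})$ of the points $x\in X\setminus U_h$. Hence
\[ s(X)\ge g(d-h)-g(d)-O(m^{k-3}). \]
Pass to a subsequence which realizes the lower limit and along which $h/m\to\alpha$. Then $\int_{u-\alpha}^uf_{k-1}=\mu f_k(u)$, and the lower limit is at least
\[ -\int_{u-\alpha}^u\beta_{k-1}f_{k-1}\Big/\int_{u-\alpha}^uf_{k-1}. \]
Since $\beta_{k-1}$ is strictly decreasing, comparison with \eqref{Mean} gives the assertion.

For general $G$, let $\tilde X\subset B$ be the preimage of $X$, and count the orbits in $\tilde X$ and $\nabla\tilde X$ by Burnside's lemma. A permutation other than the identity or a transposition fixes $O(m^{k-3})$ points of each level. A transposition $\tau$ fixes $O(m^{k-2})$ points of each level, and it fixes some index $a$. The map $x\mapsto x+e_a$ is a bijection between the $\tau$-fixed points of consecutive levels, apart from $O(m^{k-3})$ points on each side, and it takes points of $\tilde X$ into $\nabla\tilde X$. Therefore
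\[ |G||X|=|\tilde X|+O(m^{k-2}),\qquad |G|\,s(X)\ge s(\tilde X)-O(m^{k-3}). \]
In the same way, $|G|(q_{i+1}-q_i)=|B_{i+1}|-|B_i|+O(m^{k-3})$. So the general case follows from that of the trivial group.
\end{proof}

Next we consider sets which are not constrained by the upper faces of the box. A vector is {\em constant} if all of its coordinates are equal.

\begin{lem}\label{Orthant}
Let $k\ge3$ and $G\le S_k$. There is an injection $\iota$ of $\bZ_{\ge0}^k/G$ into itself with $x\lessdot\iota(x)$ for all $x$. Moreover, there is $\gamma_k>0$ such that every subset $X$ of a level of $\bZ_{\ge0}^k/G$ with $A$ non-constant elements satisfies
\[ s(X)\ge\gamma_kA^{(k-2)/(k-1)}. \]
\end{lem}

\begin{proof}
Define $\iota$ by choosing a representative of each orbit and raising one of its largest coordinates by 1. The result has a unique largest coordinate, and lowering it recovers the orbit. So $\iota$ is injective.

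Let $\tilde X$ and $S$ be the preimages in $\bZ_{\ge0}^k$ of $X$ and of $\nabla X\setminus\iota(X)$. Then $|S|\le k!\,s(X)$. For $z\in\tilde X$ and any index $a$, either $z+e_a\in S$, or $z+e_a$ has a unique largest coordinate and lowering it gives a point of $\tilde X$. Call a point {\em near} $S$ if its distance from $S$ is bounded in terms of $k$. Let $Y$ be the set of non-constant $x\in\tilde X$ with $x_1\ge\dots\ge x_k$.

Every $x\in Y$ with $x_1-x_2\le k$ is near $S$. Indeed, if $x_1=x_2$ then $x+e_k\in S$, and if $x_1=x_2+1$ then $x+e_2\in S$, because these points have no unique largest coordinate. If $x_1-x_2\ge2$, then either $x+e_2\in S$, or $x+e_2-e_1\in Y$ and we repeat the argument with a smaller gap.

For $2\le j\le k$, put $v_j=e_2+\dots+e_j-(j-1)e_1$. Consider a line parallel to $v_j$ which meets $Y$, and let $x$ be its last point in $Y$ in the direction $v_j$. If $x_1-x_2>k$, then $x+v_j$ is weakly decreasing and non-constant, so it is not in $\tilde X$. Walk from $x$ to $x+v_j$ by the steps $e_2-e_1,\dots,e_j-e_1$. At the first step $z\mapsto z+e_a-e_1$ which leaves $\tilde X$, the largest coordinate of $z+e_a$ is the first, so $z+e_a\in S$. Thus $x$ is near $S$ in all cases.

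It follows that $Y$ meets $O(|S|)$ lines parallel to $v_j$. The vectors $v_2,\dots,v_k$ are a basis of the lattice of integer vectors with sum zero, so (C) gives $|Y|^{k-2}=O(|S|^{k-1})$. The same bound holds for each of the $k!$ orderings of the coordinates.
\end{proof}

We return to box quotients. A coordinate $x_a$ is {\em full} if $x_a=m_a$. An element is {\em exceptional} if all of its non-full coordinates are equal. In dimension $k$ there are at most $2^k$ exceptional elements in each level. Write $X^*$ for the set of non-exceptional elements of $X$.

The next result says that, apart from exceptional elements, a sparse set in dimension $n$ obeys the bound which Lemma \ref{Dense} gives in dimension $n-1$. By \eqref{Mono}, this is a strict gain.

\begin{prop}\label{Sparse}
Let $n\ge5$ and $u>0$, and let $c<-\beta_{n-1}(u)$ be a real number. There is $\eta>0$ with the following property. Let $m>1/\eta$, let $Q$ be a box quotient of dimension $k\le n$ with sides within $\eta m$ of $m$, and let $X$ be a subset of a level whose depth is within $\eta m$ of $um$. If $k=n$, assume also that $|X|\le\eta m^{n-1}$. Then
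\begin{equation}\label{Sp}
s(X)\ge c|X^*|/m.
\end{equation}
If $k=n$, one may add $\frac12\gamma_n|X^\circ|^{(n-2)/(n-1)}$ to the right side, where $X^\circ$ is the set of elements of $X^*$ with all coordinates at most $3m/4$.
\end{prop}

\begin{proof}
We use induction on $k$, for all $c$ simultaneously. At each stage, $\eta$ is chosen last and is sufficiently small.

Let $k\le2$. If $u>2$ or $k=0$, then $X$ is empty. Otherwise $u\le2\le(n-1)/2$, so $c<0$ and we need only consider negative surplus. This does not occur for $k=1$. For $k=2$, the covering relations between consecutive levels form a path. Hence $s(X)<0$ only if $X=Q_i$ and $q_{i+1}=q_i-1$, in which case $s(X)=-1$. By (A), this forces $u\le1$. But then $|X^*|\ge um/3$ and $c<-(n-2)/u\le-3/u$, which gives \eqref{Sp}.

Now let $k\ge3$. Choose $c'$ with $c<c'<-\beta_{n-1}(u)$, and put $\ep=(c'-c)/2$. Choose $\eta'<\min(u/(6n),1/4)$ which works for $c'$ in all dimensions below $k$. Put $\theta=\eta'/(2n)$, and require $\eta\le\eta'/2$. Choose $H\ge\ep$ with $2kHe^{-H\theta/2}<\ep$, and then $\zeta>0$ such that
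\begin{equation}\label{Zeta}
\tfrac12\gamma_kA^{(k-2)/(k-1)}\ge(kH+|c'|)A/m\qquad\text{for }0\le A\le\zeta m^{k-1}.
\end{equation}
For $k<n$, the inequality \eqref{Sp} holds for all $X$ with $|X|>\zeta m^{k-1}$ once $\eta$ is small. Indeed, a sequence of counterexamples with $\eta\to0$ would have $f_k(u)>0$ and would contradict Lemma \ref{Dense}, since $-\beta_k(u)\ge-\beta_{n-1}(u)>c$. So for every $k\le n$ we may assume $|X|\le\zeta m^{k-1}$.

We will use the following observation twice. Consider an exceptional element of depth at least $um/2$, in a box with at most $n$ sides, all within $\eta'm$ of $m$. The common value $v$ of its non-full coordinates satisfies
\begin{equation}\label{Value}
v\le(1+\eta')m-um/(2n)<(1-\eta')m-1.
\end{equation}

{\em Step 1: a threshold.} Let $A(h)$ count the elements of $X^*$ with $x_a\le m_a-h$ for all $a$. We claim that some integer $h\in[1,\theta m]$ satisfies
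\begin{equation}\label{Layer}
k\big(A(h)-A(h+1)\big)\le\big(kHA(h)+\ep|X^*|\big)/m.
\end{equation}
If not, then $X^*\ne\emptyset$, and $A'(h)=A(h)+\ep|X^*|/(kH)$ satisfies $A'(h+1)<(1-H/m)A'(h)$ throughout this range. Since $A'(1)\le2|X^*|$, we get $\ep/(kH)\le2e^{-H\theta/2}$, contrary to the choice of $H$. Fix $h$ as in \eqref{Layer}, and put $A=A(h)$.

{\em Step 2: cells.} Call $x_a$ {\em high} if $x_a>m_a-h$. Partition $Q$ into {\em cells} according to the $G$-orbit of the pattern formed by the positions and values of the high coordinates. Each cell is a box quotient. Its sides are the numbers $m_a-h$ for the remaining positions, and its group is induced by the stabilizer of the pattern. For a cell $F$, put
\[ \sigma_F=|(\nabla X)\cap F|-|X\cap F|. \]
Then $s(X)=\sum_F\sigma_F$, and $\sigma_F$ is at least the surplus of $X\cap F$ inside $F$.

Let $F_0$ be the cell with no high coordinates. An element of $X\cap F_0$ lies in $X^*$ exactly when it is non-constant. It can have an upper cover outside $F_0$ only if $x_a=m_a-h$ for some $a$. By \eqref{Value} such elements are non-constant, so there are $A(h)-A(h+1)$ of them. Lemma \ref{Orthant}, \eqref{Layer} and \eqref{Zeta} now give
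\begin{equation}\label{Inner}
\sigma_{F_0}\ge\tfrac12\gamma_kA^{(k-2)/(k-1)}+(c'A-\ep|X^*|)/m.
\end{equation}

Any other cell $F$ has dimension less than $k$. Passing from $Q$ to $F$ changes depths by at most $kh$, so the induction hypothesis applies to $X\cap F$ with the constant $c'$. Put $X'=X^*\setminus F_0$, and let $X''$ consist of the elements of $X'$ which are exceptional in their own cells. An exceptional element of $Q$ is also exceptional in its cell, so
\begin{equation}\label{Outer}
\Sigma:=\sum_{F\ne F_0}\sigma_F\ge c'(|X'|-|X''|)/m.
\end{equation}

{\em Step 3: exceptional elements of the cells.} We claim that
\begin{equation}\label{Outer2}
\Sigma\ge(c'-\ep)|X'|/m.
\end{equation}
This is immediate from \eqref{Outer} if $c'\le0$. Suppose $c'>0$. Then $u>(n-1)/2\ge2$, and $\sigma_F\ge0$ for all $F\ne F_0$.

Let $x\in X''$. The coordinates with $x_a<m_a-h$ are all equal, but $x$ is not exceptional in $Q$. So $m_a-h\le x_a<m_a$ for some $a$. The element $y=x+e_a$ belongs to $\nabla X$ and to some cell $F\ne F_0$, and it is exceptional in $F$.

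We show that $\sigma_F\ge1$. If $X\cap F$ has an element which is not exceptional in $F$, this follows from the induction hypothesis, since $\sigma_F$ is an integer. Otherwise, consider any $z\in X\cap F$. Since $u>2$, at least two coordinates of $z$ are non-full in $F$. By \eqref{Value}, raising one of them leaves it non-full, so no upper cover of $z$ in $F$ is exceptional in $F$. Thus $y$ lies outside the shadow of $X\cap F$ in $F$. That shadow has at least $|X\cap F|$ elements by induction, so again $\sigma_F\ge1$.

At most $\Sigma$ cells arise in this way. Each contains at most $2^k$ possible elements $y$, and each $y$ has at most $k$ lower covers. So $|X''|\le k2^k\Sigma$. By \eqref{Outer}, we have $\Sigma\ge c'|X'|/(m+c'k2^k)$, which proves \eqref{Outer2} for large $m$.

Finally, add \eqref{Inner} and \eqref{Outer2}. Since $A+|X'|=|X^*|$, we obtain
\[ s(X)\ge c|X^*|/m+\tfrac12\gamma_kA^{(k-2)/(k-1)}. \]
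As $m_a-h\ge3m/4$ for all $a$, we have $A\ge|X^\circ|$, and both assertions follow.
\end{proof}

\section{Selecting and switching chains}

In this section $Q$ has dimension $n\ge5$. Put $d_0=n2^{n+1}$. We first show that Lemma \ref{Extend}(2) applies to any nearly uniform weight which vanishes on the covers of exceptional elements.

\begin{lem}\label{Weights}
There is $\kappa\in(0,1)$, depending only on $n$, with the following property. Suppose $m>1/\kappa$, the sides of $Q$ are within $\kappa m$ of $m$, and $1/\kappa<i<N/2$. Put $\delta=q_{i+1}-q_i$ and $\lambda=\delta/q_{i+1}$. Then $0\le\lambda\le1/2$.

Moreover, let $D\subset Q_{i+1}$ contain all upper covers of exceptional elements of $Q_i$, with $|D|\le d_0$. Let $\omega$ be a weight on $Q_{i+1}$ of total $\delta$, with $\omega=0$ on $D$ and $|\omega-\lambda|\le\kappa\lambda$ elsewhere. Then $\omega(\nabla X)\le s(X)$ for every $X\subset Q_i$.
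\end{lem}

\begin{proof}
We have $\lambda\ge0$ by (A). Suppose there are counterexamples with $\kappa\to0$. Whenever $i\le m/2$, replace $m$ and all sides by $2i$. This does not affect $Q_i$, $Q_{i+1}$ or their exceptional elements. After passing to a subsequence, we have a cubical sequence with $i/m\to t\in[1/2,n/2]$. By Lemma \ref{Dense},
\[ m\lambda\to\beta:=\beta_n(t)=-\beta_n(n-t)\ge0. \]
In particular $\lambda\to0$, so it is the last assertion which fails. We may assume $|X|/q_i\to\mu$.

Suppose $\mu<1$. There is a constant $c>\beta$ such that eventually $s(X)\ge c|X^*|/m$. This follows from Lemma \ref{Dense} if $\mu>0$, and from Proposition \ref{Sparse} and \eqref{Mono} if $\mu=0$. If $X^*$ is empty, then $\omega(\nabla X)=0\le s(X)$. Otherwise $s(X)\ge1$, so
\[ |\nabla X|\le|X^*|+2^n+s(X)\le(m/c+2^n+1)s(X). \]
Hence $\omega(\nabla X)\le(\beta/c+o(1))s(X)\le s(X)$, a contradiction.

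Suppose $\mu=1$, and put $Z=Q_{i+1}\setminus\nabla X$. Since $\Delta Z\subset Q_i\setminus X$, we have
\[ |Z|\le n|\Delta Z|=o(m^{n-1})\qquad\text{and}\qquad s(X)\ge\delta-(|Z|-|\Delta Z|). \]
As $\omega(\nabla X)=\delta-\omega(Z)$, a counterexample has $|Z|-|\Delta Z|>\omega(Z)\ge0$. Choose $b$ with $\beta_{n-1}(t)<b<\beta$. Apply Proposition \ref{Sparse} to the image of $Z$ under complementation, with $u=t$ and $c=-b$. It shows that $b>0$ and
\[ 1\le|Z|-|\Delta Z|\le b|Z|/m. \]
So $|Z|\to\infty$, and $\omega(Z)\ge(1-\kappa)\lambda(|Z|-d_0)=(\beta+o(1))|Z|/m$. This eventually exceeds $b|Z|/m$, again a contradiction.
\end{proof}

By applying a small bias at every step, we can now make a chosen family of chains outlast all the others.

\begin{prop}\label{Select}
There is an integer $j_0$, depending only on $n$, such that the following holds in every cubical sequence. Suppose $Q$ is decomposed down to a level $j_1$ with $m/2\le j_1\le N/2$, and at least $m^{n-1-o(1)}$ of the long chains are marked. Then, for large $m$, the decomposition extends down to level $j_0$ in such a way that every long chain is a prolongation of a marked chain. Moreover, $q_{j_0}-q_{j_0-1}\ge2$.
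\end{prop}

\begin{proof}
Put $\rho=\kappa/3$ and $M=\lceil8d_0/\rho\rceil$. For fixed $j$ and large $m$, the level $Q_j$ is the $j$th level of $\bZ_{\ge0}^n/G$. The successive differences of the level sizes of the latter poset tend to infinity, by Lemma \ref{Dense} applied to cubes of side $2j$. So we can fix $j_0>1/\kappa$ such that, for large $m$, we have $q_{j_0}\ge2M$ and $q_j-q_{j-1}\ge2$ for $j_0\le j\le j_0+2M$.

Consider the step from level $i+1$ to level $i\ge j_0$, with $\delta$ and $\lambda$ as in Lemma \ref{Weights}. There are $q=q_{i+1}\ge2M$ long chains. Say $v$ are marked and $z$ are unmarked, where marks are inherited under prolongation. Let $D$ be the set of long chains for which the bottom element, or the complement of the top element, covers an exceptional element. Then $|D|\le d_0$. Let $q_*,v_*,z_*$ be the corresponding counts outside $D$. Define $\omega=0$ on $D$, and elsewhere put
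\[ \omega=\frac{\delta}{q_*}\Big(1+\rho\frac{v_*}{q_*}\Big)\ \text{ if unmarked},\qquad
\omega=\frac{\delta}{q_*}\Big(1-\rho\frac{z_*}{q_*}\Big)\ \text{ if marked}. \]
The total weight is $\delta$, and $|\omega-\lambda|\le\kappa\lambda$ outside $D$. Lemma \ref{Weights} applies at the bottom and, by complementation, at the top. So Lemma \ref{Extend}(2) gives an extension in which the number of unmarked chains that stop is at least
\begin{equation}\label{Stop}
\delta\Big(\frac{z_*}{q_*}+\rho\frac{v_*z_*}{q_*^2}\Big)\ge\lambda\Big(z+\rho\frac{vz}{q}-2d_0\Big).
\end{equation}
Here we used $|z_*/q_*-z/q|\le d_0/q$, and the fact that $x+\rho x(1-x)$ is 2-Lipschitz on $[0,1]$. We use such an extension at every step. Note that $z$ never increases.

If $v,z\ge M$, then $2d_0\le\rho vz/(2q)$, so the new counts $v',z'$ satisfy
\[ z'\le z\Big(1-\lambda-\frac{\rho\lambda v}{2q}\Big),\qquad v'\ge v\Big(1-\lambda+\frac{\rho\lambda z}{2q}\Big). \]
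The two brackets differ by $\rho\lambda/2$, and the second lies in $(0,1]$. Since $\lambda\le1/2$, we get
\[ \frac{z'}{v'}\le\Big(1-\frac{\rho\lambda}2\Big)\frac zv\le(1-\lambda)^{\rho/4}\,\frac zv. \]
As $q_i=(1-\lambda)q$, the quantity $\Phi=z/(vq^{\rho/4})$ does not increase in such a step.

At level $j_1$, the number $q$ has order $m^{n-1}$, so $\Phi\le m^{-(n-1)\rho/4+o(1)}\to0$. Also, $\Phi<1/(2M)$ forces $v\ge M$, since $v<M$ would give $z\ge q/2$ and $\Phi\ge1/(2M)$. Thus, for large $m$, the quantity $\Phi$ does not increase as long as $z\ge M$. It follows that $z<M$ at level $j_0+2M$: otherwise $z\le\Phi q^2\to0$ there, because $q$ is bounded at that level.

In at least $M$ of the remaining $2M$ steps, $i$ is not divisible by $n$. In such a step $Q_i$ has no exceptional element, so $D=\emptyset$. Since $\delta>0$, the left side of \eqref{Stop} is positive unless $z=0$, and so at least one unmarked chain stops. Hence none reaches level $j_0$.
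\end{proof}

Next we construct the bundle in which chains can be permuted. Distances in $\bZ^n$ are measured in the maximum norm. Let $S(w)$ be the set of points of rank zero within distance $w$ of the origin. The local move below is the familiar flip of a hexagon in a lozenge tiling.

\begin{lem}\label{Switch}
There is a partition $\cD$ of $\bZ^n$ into saturated chains, each meeting every level, with the following property. For every $J$ there is an integer $\Gamma\ge1$ such that the following holds for all integers $w\ge1$ and $\ell\ge\Gamma w$. Let $T$ be the union of the segments, from rank $0$ to rank $\ell$, of the chains through $S(\Gamma w)$. Let $\pi$ be an even permutation of $S(\Gamma w)$ which moves at most $J$ points, all in $S(w)$. Then $T$ has a partition into saturated chains in which the chain starting at each $x\in S(\Gamma w)$ ends at the top of the segment through $\pi(x)$.
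\end{lem}

\begin{proof}
Given distinct indices $a_0,a_1,a_2$ and $r\in\bZ_3$, write $b_j=e_{a_j}$ for $j\in\bZ_3$, and put $\chi(x)=x_{a_1}+2x_{a_2}+r\in\bZ_3$. Adding $b_j$ increases $\chi$ by $j$. Define a {\em block} of six steps, starting from a given level, as follows. A point $x$ with $\chi(x)=j$ moves successively by
\[ b_j,\quad b_{-j},\quad b_{j+1},\quad b_{1-j},\quad b_{j+2},\quad b_{2-j}. \]
After any fixed number of steps, the value of $\chi$ is $\pm j$ plus a constant, so it determines $j$. Hence each step is a bijection between consecutive levels. The whole block acts as translation by $2(b_0+b_1+b_2)$, which preserves $\chi$.

Suppose $z$ lies one level below the start of the block, and $\chi(z)=1$. The first step sends $z+b_j$ to $z+b_j+b_{j+1}$ for each $j$. We may send it to $z+b_j+b_{j-1}$ instead. This uses the same points and permutes the three chains cyclically.

A {\em round} consists of one block for each ordered triple and each $r$, with the three blocks of each triple placed consecutively. Repeating rounds in both directions from rank zero defines $\cD$. Label each chain by its point of rank zero. At the start of any block, the positions of the chains are a common translate of their labels. So in any one round we can rotate any one {\em triangle} of labels $\{z+e_a,z+e_b,z+e_c\}$, in either direction. It remains to write $\pi$ as a product of $O(w)$ rotations of triangles in $S(O(w))$, with constants depending on $n$ and $J$.

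Call two labels adjacent if they differ by some $e_a-e_b$. Two adjacent labels lie in $n-2\ge3$ triangles. So one can be moved to the other by a rotation which fixes two further prescribed labels. Also, two labels at distance $O(w)$ are joined by a path of length $O(w)$ avoiding two further prescribed labels. Indeed, the neighbors of any label span a 2-connected graph, which provides bounded detours.

We can therefore move any three points of $S(w)$, one after another, onto a fixed triangle in $S(1)$, using $O(w)$ rotations inside $S(O(w))$. By conjugation, every 3-cycle on $S(w)$ is a product of $O(w)$ such rotations. Finally, $\pi$ is a product of at most $J$ such 3-cycles.
\end{proof}

We place this bundle in the members of a cubical sequence. Fix $J$, take $\Gamma$ from Lemma \ref{Switch}, and put
\[ w=\lfloor m/\log m\rfloor,\qquad j_1=\lfloor N/2\rfloor-\Gamma w,\qquad \ell=N-2j_1. \]
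Choose $p\in B$ of rank $j_1$ such that $p/m$ converges to a point of $(1/3,2/3)^n$ with strictly decreasing coordinates. For a small fixed $\xi>0$ and large $m$, the ball of radius $2\xi m$ about $p$ consists of strictly decreasing vectors in $[m/3,2m/3]^n$. We identify this ball with its image in $Q$, which contains no exceptional elements. Translate $\cD$ and $T$ by $p$. Then $T$ is a disjoint union of symmetric chains of $Q$ from level $j_1$ to level $N-j_1$. It lies within distance $r_0-2$ of $p$, for some integer $r_0=O(w)$.

\begin{lem}\label{Middle}
For large $m$, the set $R=Q\setminus T$ has a decomposition down to level $j_1$.
\end{lem}

\begin{proof}
We first claim that, for large $m$ and $j_1\le i<N-j_1$,
\begin{equation}\label{Hall}
|\nabla X\setminus T|\ge|X|\qquad\text{whenever }X\subset R_i\text{ and }|X|\le\tfrac23|R_i|.
\end{equation}
Suppose there is a sequence of counterexamples, with $|X|/q_i\to\mu\le2/3$. For an integer $r\in[r_0,\xi m]$, let $X_r$ be the part of $X$ outside the ball of radius $r$ about $p$. Let $d(r)$ count the elements of $X$ at distance exactly $r$ from $p$.

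The set $\nabla X_r$ avoids $T$. Moving one step up along $\cD$ injects $X\setminus X_r$ into $\nabla X\setminus T$. The image of $x$ can lie in $\nabla X_r$ only if some $x+e_a-e_b$ lies in $X_r$, and then $x$ is at distance exactly $r$. Thus $|\nabla X\setminus T|-|X|\ge s(X_r)-d(r)$, and so
\begin{equation}\label{Cut}
d(r)>s(X_r)\qquad(r_0\le r\le\xi m).
\end{equation}

If $\mu>0$, then $X_{r_0}$ also has limiting density $\mu$. Since $\beta_n(n/2)=0$, the strict inequality in Lemma \ref{Dense} shows that $s(X_{r_0})$ is at least a positive constant times $m^{n-2}$. But $d(r_0)=O(w^{n-2})$, which contradicts \eqref{Cut}.

If $\mu=0$, let $V(r)$ count the elements of $X$ whose distance from $p$ lies in $(r,\xi m]$. Proposition \ref{Sparse} applies to $X_r$ with $u=n/2$ and $c=0$, because $\beta_{n-1}(n/2)<0$. Together with \eqref{Cut}, it gives
\[ V(r-1)-V(r)=d(r)>\tfrac12\gamma_nV(r)^{(n-2)/(n-1)}. \]
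Since $V$ takes integer values, $V(r-1)^{1/(n-1)}-V(r)^{1/(n-1)}$ is bounded below by a positive constant. Summing over $r$ shows that $|X|$ is at least a positive constant times $m^{n-1}$. This contradiction proves \eqref{Hall}. After complementation, the same argument proves the analogue of \eqref{Hall} for lower shadows.

From now on take shadows inside $R$. Let $j_1\le i<N/2$, and put $\delta=|R_{i+1}|-|R_i|=q_{i+1}-q_i\ge0$. Suppose $X\subset R_i$ and $|X|\ge|R_i|/2$. The lower shadow of $Z=R_{i+1}\setminus\nabla X$ has at most $|R_i|-|X|\le|R_i|/2$ elements. By the lower version of \eqref{Hall}, the set $Z$ has no subset of size $\lfloor\frac23|R_{i+1}|\rfloor$. That inequality therefore applies to $Z$ itself, and gives $|Z|\le|R_i|-|X|$. In other words, $|\nabla X|\ge|X|+\delta$.

So $|\nabla X|\ge|X|$ for all $X\subset R_i$, with an extra $\delta$ if $|X|\ge|R_i|/2$. The same holds for lower shadows of sets $Y\subset R_{N-i}$. Start with the singletons of the middle level if $N$ is even. If $N$ is odd, start with a perfect matching between the two middle levels, which exists by Hall's theorem. At each later step, if $|X|+|Y|>|R_i|$ then one of $X,Y$ has size at least $|R_i|/2$, so
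\[ |\nabla X\cap\Delta Y|\ge|X|+|Y|+\delta-|R_{i+1}|=|X|+|Y|-|R_i|. \]
By Lemma \ref{Extend}(1), the decomposition extends down to level $j_1$.
\end{proof}

\section{Proof of the theorem}

\begin{thm}\label{Box}
For every $n$ there is $\eta\in(0,1)$ such that, if $m\ge1/\eta$, every box quotient of dimension $n$ with sides within $\eta m$ of $m$ is a symmetric chain order.
\end{thm}

\begin{proof}
By Proposition \ref{Small} we may assume $n\ge5$. If the statement fails, there is a cubical sequence of counterexamples, since $S_n$ has finitely many subgroups. We show that its members are symmetric chain orders for large $m$.

Take $j_0$ from Proposition \ref{Select}. For large $m$, the levels $Q_0,\dots,Q_{j_0}$ are those of $\bZ_{\ge0}^n/G$, so $J=q_{j_0}$ is independent of $m$. Place the bundle $T$ in $Q$ as above, using this value of $J$. The segments of $T$, together with the chains from Lemma \ref{Middle}, form a decomposition of $Q$ down to level $j_1$. Mark the segments which start in $p+S(w)$. Their number has order $w^{n-1}=m^{n-1-o(1)}$. By Proposition \ref{Select}, the decomposition extends down to level $j_0$ so that each of the $J$ long chains contains a marked segment.

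The ends of the long chains define a bijection $\phi:Q_{j_0}\to Q_{N-j_0}$. By Lemma \ref{Switch}, we can change the decomposition inside $T$ so as to compose $\phi$ with any even permutation. Every other chain keeps its endpoints, so all chains remain symmetric.

The injection $\iota$ of Lemma \ref{Orthant} partitions $Q_0\cup\dots\cup Q_{j_0}$ into saturated chains $I_x$, one ending at each $x\in Q_{j_0}$. Their complements partition $Q_{N-j_0}\cup\dots\cup Q_N$. Since $q_{j_0}-q_{j_0-1}\ge2$, there are distinct $y,y'$ for which $I_y$ and $I_{y'}$ are singletons. Consider two bijections $Q_{j_0}\to Q_{N-j_0}$: complementation, and complementation composed with the transposition of $y$ and $y'$. One of them differs from $\phi$ by an even permutation, so we may assume that it equals $\phi$.

Now attach the chains $I_x$ and their complements to the ends of the long chains. Each long chain gains equally many elements at its two ends. The result is a symmetric chain decomposition of $Q$.
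\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Put $K_n=1/\eta$, with $\eta$ as in Theorem \ref{Box}, and let $m$ be the length of $C$. Then $m\ge1/\eta$ and $\rk(\cP)\le\eta m$. Each chain in a symmetric chain decomposition of $\cP$ has some length $\ell\le\rk(\cP)$. Its product with $C$ splits into symmetric chains of lengths $m+\ell,m+\ell-2,\dots,m-\ell$ \cite{dB}. So $\cP\times C$ has a symmetric chain decomposition $C_1,\dots,C_r$ in which all lengths are within $\eta m$ of $m$.

The group $G$ permutes the boxes $C_\alpha=C_{\alpha_1}\times\dots\times C_{\alpha_n}$, where $\alpha\in\{1,\dots,r\}^n$. Choose one $\alpha$ from each orbit, and let $G_\alpha$ be its stabilizer. The natural map
\[ \bigsqcup_\alpha C_\alpha/G_\alpha\longrightarrow(\cP\times C)^n/G \]
is a bijection. It sends covering relations to covering relations, and the image of each piece is centered at the middle rank. Each piece is a symmetric chain order by Theorem \ref{Box}, and hence so is $(\cP\times C)^n/G$.
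\end{proof}

\end{document}
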